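\documentclass{amsart}

\usepackage{a4wide, amssymb, amsmath}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\LL}{\mathbb L}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\p}{\mathfrak p}
\newcommand{\ph}{\pi^{\heartsuit}}
\newcommand{\one}{\mathbf 1}
\newcommand{\TMF}{\mathit{TMF}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Grmod}{Grmod}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\gl}{gl.dim}

\numberwithin{equation}{subsection}
\newtheorem{theor}{Theorem}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
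\newtheorem{defi}[equation]{Definition}
\newtheorem{remk}[equation]{Remark}
\newtheorem{exmp}[equation]{Example}
\newtheorem*{defix}{Definition}
\newtheorem*{quest}{Question}

\begin{document}

\title[Regular commutative ring spectra away from small primes]
{The derived category of a regular commutative ring spectrum away from small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a commutative ring spectrum whose homotopy ring is finitely generated and has finite global dimension $d \geq 1$. We prove that if the primes $p$ with $2p-2 \leq d+1$ are invertible, then the derived category $\D(R)$ is triangulated equivalent to the derived category of $\pi_*R$. No sparseness of $\pi_*R$ is assumed, and the theorem also covers many complete rings. It follows that the derived categories of $ku[1/2]$ and of the Lubin--Tate spectra of height $n \leq 2p-4$ are algebraic.
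\end{abstract}

\subjclass[2020]{55P43, 55P42, 18G80, 13D03}
\keywords{Commutative ring spectrum, cotangent complex, Lubin--Tate theory, module spectrum, triangulated category}

\maketitle

\section{Introduction}

Modules over the connective complex $K$-theory spectrum $ku$ were classified by Wolbert \cite{W98}, who built on work of Bousfield \cite{B85}. The ring $\pi_*ku \cong \Z[u]$, $|u|=2$, has graded global dimension two, and a $ku$-module is determined by its homotopy groups together with one class in an $\Ext^2$ group. Differential graded modules over $\Z[u]$ are classified by the same data. Thus the homotopy category $\D(ku)$ of $ku$-modules and the derived category $\D(\pi_*ku)$ of differential graded modules have the same isomorphism classes of objects. It is harder to decide whether the two categories are equivalent, since the classification does not describe how morphisms compose.

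For many ring spectra $R$ the corresponding problem has been solved by methods which originate with Franke \cite{F96}. A graded ring is \emph{$N$-sparse} if it vanishes in all degrees not divisible by $N$. Suppose that $\pi_*R$ is $N$-sparse and has graded global dimension $d$. Patchkoria \cite{Pat12} constructed an equivalence $\D(R) \sim \D(\pi_*R)$ for $d=2$ and $N \geq 4$, and Patchkoria and Pstr\k{a}gowski \cite{PP} constructed one whenever $d<N$. Their result is best stated in the following language.

\begin{defix}
The \emph{homotopy $k$-category} $h_k\mathcal C$ of an $\infty$-category $\mathcal C$ is obtained by replacing each mapping space by its $(k-1)$-truncation. A triangulated category is \emph{algebraic} if it is triangulated equivalent to the homotopy category of a pretriangulated differential graded category.
\end{defix}

Write $H\pi_*R$ for the ring spectrum associated to the ring $\pi_*R$ with zero differential. Then \cite[Theorem 8.2]{PP} provides an equivalence
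\[ h_{N-d}\Mod(R) \simeq h_{N-d}\Mod(H\pi_*R). \]
If $N-d \geq 2$, it follows that $\D(R)$ is algebraic. Barkan \cite[Theorem 3.37]{Bar} gave a symmetric monoidal version for commutative (that is, $E_\infty$) ring spectra, when $N$ is large compared with $d$.

Sparseness is a serious restriction. As soon as $\pi_2R \neq 0$, these theorems apply only for $d \leq 1$. This excludes $ku$, even after localizing at a large prime. It also excludes the spectra $\TMF_1(n)$, $n \geq 4$, of topological modular forms with level structure, and the Lubin--Tate spectra of height at least two. Some of these spectra have sparse variants at a fixed prime, but a general commutative ring spectrum does not come with such a variant. Barthel, Schlank and Stapleton \cite{BSS} used the action of $\mathbb F_p^\times$ to show that the ultraproduct over the primes of the Lubin--Tate spectra of a fixed height is formal. By itself this gives no equivalence at any single prime.

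\begin{quest}
Let $R$ be a commutative ring spectrum whose homotopy ring has finite global dimension but is not sparse. Is $\D(R)$ triangulated equivalent to $\D(\pi_*R)$ away from an explicit finite set of primes? In particular, is this so for $ku$, for $\TMF_1(n)$ and for Lubin--Tate theory?
\end{quest}

We are not aware of an answer in the literature. The aim of this paper is to give a positive one. For the three named examples it reads as follows (Theorem \ref{mainexamples}).

\begin{theor} \label{theo1}
{\rm (i)} If $R=ku[1/2]$, or $R=\TMF_1(n)[1/2]$ with $n \geq 4$, then $\D(R)$ and $\D(\pi_*R)$ are triangulated equivalent.

{\rm (ii)} Let $E$ be the Lubin--Tate spectrum of a formal group of height $n<2p-2$ over a perfect field of characteristic $p$. Then
\[ h_{2p-2-n}\Mod(E) \simeq h_{2p-2-n}\Mod(H\pi_*E). \]
The resulting equivalence $\D(E) \sim \D(\pi_*E)$ is triangulated if $n \leq 2p-4$, and it is symmetric monoidal if $3n<2p-2$.
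\end{theor}

These are instances of a general result (Theorem \ref{general}). It concerns \emph{admissible} graded rings. These are the even Noetherian rings of finite graded global dimension which are complete with respect to a homogeneous ideal, possibly zero, whose quotient is countable or a graded field. Evenness is automatic when $2$ is invertible (Lemma \ref{even}).

\begin{theor} \label{theo2}
Let $R$ be a commutative ring spectrum such that $\pi_*R$ is admissible of graded global dimension $d$, and let $k \geq 1$. Suppose that every prime $p$ with $2p-2<d+k$ is invertible in $\pi_0R$. Then
\[ h_k\Mod(R) \simeq h_k\Mod(H\pi_*R). \]
The resulting equivalence $\D(R) \sim \D(\pi_*R)$ is triangulated if $k \geq 2$, and it is symmetric monoidal if $k>2d$.
\end{theor}

For $p$-local $R$ this is exactly the range which \cite{PP} would give if $\pi_*R$ were $(2p-2)$-sparse. So commutativity can take the place of sparseness with no loss in the bound. The equivalences of Theorem \ref{theo1} do not lift to the stable $\infty$-categories, because the ring spectra in question are not Eilenberg--Mac Lane spectra.

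The monoidal part of Theorem \ref{theo2} produces ring spectra from algebras that satisfy no flatness or regularity condition. For example, the Landweber exact functor theorem attaches a cohomology theory to an elliptic curve under a flatness hypothesis, and the methods of \cite{Str} apply to localized regular quotients. We obtain the following (Theorem \ref{elliptic}).

\begin{theor} \label{theo3}
Every elliptic curve over every $\Z[1/6]$-algebra is realized by a homotopy commutative elliptic spectrum, functorially in the homotopy category.
\end{theor}

We point out what is not proved here. We make no claim about distinguished triangles when $k=1$, and we do not show that the set of primes in Theorem \ref{theo2} is the smallest possible. The formality theorem on which the proof rests is optimal (Remark \ref{optimal}). Consequently our method says nothing about $ku$ at the prime $2$, or about Lubin--Tate spectra of height $n \geq 2p-2$.

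\subsection*{Methods of the proofs}
Consider the Whitehead tower of $R$ as a commutative algebra in filtered spectra, and truncate it so that each stage has at most $m+1$ homotopy groups. Call the result $T_mR$. The homotopy $(m+1-d)$-category of $R$-modules can be recovered from $T_mR$. This is a form of Goerss--Hopkins theory \cite{GH, PV}, and its use for algebraicity is due to Pstr\k{a}gowski \cite{Pst} and to \cite{PP}. The idea of treating monoidal structures through multilinear maps of bounded arity is Barkan's \cite{Bar}. We include short proofs of the versions that we need.

The new step is Theorem \ref{formal}: for $p$-local $R$ with admissible homotopy ring, the commutative algebra $T_{2p-3}R$ depends only on $\pi_*R$. Under a sparseness hypothesis such a statement holds because the obstruction groups vanish for degree reasons. Here we identify the obstructions with topological Andr\'e--Quillen cohomology classes \cite{Bas, HA} of cohomological degree at least three. Below degree $2p-2$ these classes come from classical Andr\'e--Quillen cohomology, and for an admissible ring the classical groups vanish from degree three on.

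\section{Preliminaries}

\subsection{Graded commutative algebra}

Graded rings are $\Z$-graded and graded commutative. For such a ring $A$, we write $\Grmod A$ for the category of graded modules and $\gl A$ for its global dimension. The groups $\Ext^s_A$ are formed in $\Grmod A$ or in its derived category. The shift $M(j)$ of a graded module is given by $M(j)_n=M_{n+j}$. We call $A$ \emph{even} if it vanishes in odd degrees, and a \emph{graded field} if it is non-zero and all its non-zero homogeneous elements are units. We will use the standard fact that if $A$ is even and its underlying ring is regular, then $\gl A$ is the supremum of the heights of the homogeneous prime ideals.

\begin{defi} \label{admissible}
A graded ring $A$ is \emph{admissible} if the following hold.

(i) The ring $A$ is even and Noetherian, and $\gl A<\infty$.

(ii) There is a homogeneous ideal $I$ such that $A \cong \lim_r A/I^r$ in each degree, and such that $A/I$ is countable or a graded field.
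\end{defi}

If $A$ is finitely generated, then (ii) holds with $I=0$.

\begin{lem} \label{even}
Let $A$ be a Noetherian graded ring with $\gl A<\infty$ in which $2$ is invertible. Then $A$ is even.
\end{lem}

\begin{proof}
Suppose that $x \neq 0$ has odd degree, so that $x^2=0$. Among the non-zero homogeneous elements of $Ax$ choose $y$ with maximal annihilator $\p$. Then $\p$ is a homogeneous prime ideal, and $y \in \p$ because $y^2=0$. The homogeneous elements outside $\p$ have even degree. Inverting them gives a graded local Noetherian ring $A'$ in which $y \neq 0$. The module $A'/\p A'$ has finite projective dimension and is not free. Hence its minimal free resolution has a last non-zero differential, which is injective and has entries in $\p A'$. This is impossible, since such a differential kills $y$ times any basis element.
\end{proof}

\subsection{Module spectra and homotopy categories}

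We use the language of \cite{HA}. Mapping spaces are denoted by $\Map$ and mapping spectra by $\map$. For a commutative ring spectrum $R$ we put $\D(R)=h_1\Mod(R)$.

Let $A$ be an even graded ring. Differential graded $A$-modules form a presentably symmetric monoidal stable $\infty$-category whose unit is a compact generator. By \cite[Proposition 7.1.2.7]{HA} it is equivalent to $\Mod(HA)$ for a commutative ring spectrum $HA$ with $\pi_*HA \cong A$. We write $\D(A)$ for $\D(HA)$. This should be distinguished from the derived category of the abelian category $\Grmod A$, whose objects carry two gradings.

\begin{prop}[{\cite[Appendix B]{Pst}}] \label{htwo}
Let $\mathcal C$ and $\mathcal C'$ be stable $\infty$-categories. An equivalence $h_2\mathcal C \simeq h_2\mathcal C'$ induces a triangulated equivalence $h_1\mathcal C \sim h_1\mathcal C'$.
\end{prop}

\subsection{Filtered spectra} \label{filtered}

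References for this subsection are \cite[Section 3]{Rot} and \cite[Section 3]{Rak}. Let $\Fil$ be the $\infty$-category of diagrams of spectra
\[ X=(\cdots \to X_{n+1} \to X_n \to \cdots), \]
with the Day convolution product and unit $\one$. Let $S^{(n)}$ be the object which is $S^n$ in levels $\leq n$ and zero above. It corepresents $X \mapsto \Sigma^{-n}X_n$, and $S^{(0)}=\one$.

We give $\Fil$ the t-structure in which $X$ is connective if every $X_n$ is $n$-connective. It is compatible with the tensor product. Its truncations are $(\tau_{\leq m}X)_n=\tau_{\leq n+m}X_n$, so every object is the limit of its Postnikov tower. The heart is the category of graded abelian groups with the Koszul sign rule, and the homotopy objects are
\[ \ph_j(X)_n=\pi_{n+j}(X_n). \]
Objects of the heart will be called \emph{discrete}. In particular a graded ring $A$ is a discrete commutative algebra in $\Fil$. The $A$-modules $A \otimes S^{(n)}$ are discrete, and they are compact projective generators of the connective $A$-modules. Hence the $\infty$-category of $A$-modules in $\Fil$ is the derived $\infty$-category of $\Grmod A$, with the derived tensor product.

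Put $X\langle r \rangle_n=X_{n+r}$. The structure maps give a map $X\langle r \rangle \to X$ with cofibre $C_r \otimes X$, where $C_r$ is the cofibre of $\one\langle r \rangle \to \one$. The object $C=C_1$ is a connective commutative algebra, and $C$-modules are symmetric monoidally equivalent to graded spectra \cite[Section 3.2]{Rot}. Under this equivalence the weight $n$ part of a module $M$ is $M_n$. Since $\tau_{\leq 0}C=\Z$, every graded ring is a commutative $C$-algebra in a unique way.

The functor $\colim$ from $\Fil$ to spectra is symmetric monoidal, and its right adjoint sends a spectrum to the constant diagram. Taking the connective cover of the constant diagram gives the \emph{Whitehead tower}
\[ (\nu X)_n=\tau_{\geq n}X. \]
The functor $\nu$ is lax symmetric monoidal, and $\colim \circ \,\nu$ is the identity as a lax symmetric monoidal functor. We have $\ph_j(\nu X)=(\pi_*X)(j)$ for $j \geq 0$. For $m \geq 0$ we set
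\[ T_mX=\tau_{\leq m}\nu X, \qquad \text{so that} \qquad (T_mX)_n=\tau_{\leq n+m}\tau_{\geq n}X. \]
If $R$ is a commutative ring spectrum, then $\nu R$ and $T_mR$ are connective commutative algebras in $\Fil$, and $T_0R$ is the graded ring $\pi_*R$.

\begin{lem} \label{nu}
Let $R$ be a commutative ring spectrum and $X$ an $R$-module.

{\rm (i)} We have $T_mR \otimes_{\nu R} \nu X \simeq T_mX$. Moreover, $C \otimes \nu R \simeq \pi_*R$ as commutative $\nu R$-algebras.

{\rm (ii)} For a connective $\nu R$-module $M$, the functor $\colim$ induces an equivalence
\[ \Map_{\nu R}(M,\nu X) \simeq \Map_R(\colim M, X). \]

{\rm (iii)} The functor $\nu$ preserves sums, and $\nu(\Sigma^nR) \simeq \nu R \otimes S^{(n)}$. It also preserves every cofibre sequence $X' \to X \to X''$ for which $\pi_*X' \to \pi_*X$ is injective.
\end{lem}

\begin{proof}
The map $(\nu X)\langle m+1 \rangle \to \nu X$ is the $(m+1)$-connective cover. Hence $T_mX \simeq C_{m+1} \otimes \nu X$ as $\nu R$-modules. Applying this to $X$ and to $R$ gives (i). In (ii) we may replace $\nu X$ by the constant diagram because $M$ is connective, and then the claim is the adjunction. Part (iii) is checked levelwise on homotopy groups.
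\end{proof}

\subsection{Cotangent complexes} \label{cotangent}

For a map $B \to B'$ of commutative algebras in $\Fil$, let $L_{B'/B}$ be the cotangent complex in the sense of \cite[Section 7.3]{HA}. It satisfies base change and transitivity, it is compatible with colimits of algebras, and for a free algebra it is the free module on the generators. We need two further facts. Both hold in any presentably symmetric monoidal stable $\infty$-category with a compatible t-structure; see \cite[Sections 7.4.1 and 7.4.3]{HA}.

\begin{prop} \label{obstruction}
Let $B$ and $B'$ be connective commutative algebras in $\Fil$.

{\rm (i)} If $B \to B'$ has $N$-connective cofibre, then $L_{B'/B}$ is $N$-connective.

{\rm (ii)} For $j \geq 1$, the map $\tau_{\leq j}B' \to \tau_{\leq j-1}B'$ is a square-zero extension. Consequently, a map $B \to \tau_{\leq j-1}B'$ lifts to $\tau_{\leq j}B'$ if and only if an obstruction in $\pi_0\Map_B(L_{B/\one},\Sigma^{j+1}\ph_jB')$ vanishes.
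\end{prop}

The classical cotangent complex of a map of commutative rings \cite{Q70, Iy} is denoted by $\LL_{B'/B}$. For an even graded ring $A$ we abbreviate $\LL_A=\LL_{A/\Z}$. It can be computed from a simplicial resolution by polynomial rings on homogeneous generators of even degree, and so it is a complex of free graded $A$-modules.

\section{Formality of the truncated Whitehead tower}

In this section we show that in a range of $m$ the algebra $T_mR$ is determined by $\pi_*R$. We first prove a vanishing result for the classical cotangent complex and then transfer it to filtered spectra.

\subsection{Vanishing of Andr\'e--Quillen cohomology}

The following lemma is a standard property of regular rings (compare \cite{Avr}). We give the argument because $\LL_A$ need not have finitely generated homology.

\begin{lem} \label{toramplitude}
Let $A$ be an even Noetherian graded ring with $\gl A<\infty$. Then $H_i(\LL_A \otimes_A M)=0$ for all $i \geq 2$ and all graded $A$-modules $M$.
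\end{lem}

\begin{proof}
Let $\p$ be a homogeneous prime ideal, $A_\p$ the ordinary localization and $\kappa$ its residue field. Since $A/\p$ has finite projective dimension, $A_\p$ is a regular local ring. Therefore $\LL_{\kappa/A}$ has homology only in degree $1$. Every field is separable over its prime field, so $\LL_{\kappa/\Z}$ has homology only in degrees $0$ and $1$. The transitivity triangle
\[ \LL_A \otimes_A \kappa \to \LL_{\kappa/\Z} \to \LL_{\kappa/A} \]
now shows that $H_i(\LL_A \otimes_A \kappa)=0$ for $i \geq 2$.

Suppose that the lemma fails. Homology commutes with filtered colimits, and every finitely generated graded module has a finite filtration by shifts of modules $A/\p$ with $\p$ a homogeneous prime. So we can choose $\p$ maximal among the homogeneous primes for which $H=H_i(\LL_A \otimes_A A/\p)$ is non-zero for some $i \geq 2$. Let $x \notin \p$ be homogeneous. By maximality, $H_{i+1}(\LL_A \otimes_A A/(\p,x))=0$, and hence $x$ acts injectively on $H$. Looking at leading terms, we see that $H$ is torsion-free over the domain $A/\p$. It therefore embeds in $H_i(\LL_A \otimes_A \kappa)=0$, which is a contradiction.
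\end{proof}

\begin{prop} \label{vanishing}
If $A$ is admissible, then $\Ext^s_A(\LL_A,A(j))=0$ for all $s \geq 3$ and all $j \in \Z$.
\end{prop}

\begin{proof}
Let $I$ be as in Definition \ref{admissible}, and put $B=A/I$ and $K=\LL_A \otimes_A B$. We claim that for every graded $B$-module $M$,
\begin{equation} \label{claim}
\Ext^s_A(\LL_A,M) \cong \Ext^s_B(K,M)=0 \qquad (s \geq 3).
\end{equation}
If $B$ is a graded field, this holds because $K$ has homology only in degrees $0$ and $1$, by Lemma \ref{toramplitude}.

Suppose that $B$ is countable, and consider the triangle $K \to \LL_{B/\Z} \to \LL_{B/A}$. The middle term has countable homology. The homology modules of the last term are finitely generated over $B$, since $B$ is a quotient of the Noetherian ring $A$. So $K$ has countable homology, and we may replace it by a complex $\cdots \to K_1 \to K_0$ of countable free graded $B$-modules. Let $Q$ be the cokernel of $K_2 \to K_1$. By Lemma \ref{toramplitude}, the complex $\cdots \to K_2 \to K_1$ is a free resolution of $Q$, and
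\[ \Tor_i^B(Q,M) \cong H_{i+1}(K \otimes_B M)=0 \qquad (i \geq 1). \]
Thus $Q$ is flat and countably presented. Such a module is a sequential colimit of finitely generated free modules, so it has projective dimension at most one \cite{Jen}. For $s \geq 3$ we get $\Ext^s_B(K,M) \cong \Ext^{s-1}_B(Q,M)=0$. This proves (\ref{claim}).

Now fix $s \geq 3$ and apply (\ref{claim}) to the modules $(I^r/I^{r+1})(j)$. It follows that $\Ext^s_A(\LL_A,(A/I^r)(j))=0$ for all $r$, and that the tower of groups $\Ext^{s-1}_A(\LL_A,(A/I^r)(j))$ has surjective transition maps. Since $A$ is the limit of the tower of surjections $A/I^r$, the Milnor sequence finishes the proof.
\end{proof}

\subsection{Comparing the two cotangent complexes}

It is well known that topological and classical Andr\'e--Quillen homology differ already for polynomial rings (see \cite{RR}). We only need a lower bound for the degree in which the difference begins.

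\begin{prop} \label{compare}
Let $A$ be an even graded ring and $N \geq 2$. Suppose that every prime $p$ with $2p-2<N$ is invertible in $A$.

{\rm (i)} The graded modules $\ph_j(L_{A/C})$ vanish in odd degrees for all $j$.

{\rm (ii)} There is a map of $A$-modules $L_{A/C} \to \LL_A$ whose fibre is $N$-connective.
\end{prop}

\begin{proof}
We work in $C$-modules, that is, in graded spectra.

(i) The graded spectra concentrated in even weights are closed under colimits and tensor products. The bar resolution exhibits $A$ as a geometric realization of free commutative algebras on such objects $V$. Hence $L_{A/C}$ is a geometric realization of the modules $A \otimes_C V$, and it is concentrated in even weights.

(ii) Let $\Lambda$ be the ring obtained from $\Z$ by inverting the primes with $2p-2<N$, and let $\Sph_\Lambda$ be the corresponding localization of the sphere spectrum. In degrees $0<j<2p-3$, the $p$-local stable stems vanish by Serre's theorem, and so do the groups $H_j(\Sigma_r;\Z_{(p)})$ for all symmetric groups $\Sigma_r$ \cite{Nak60, Nak61}. By the K\"unneth theorem it follows that
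\begin{equation} \label{gap}
\pi_j\Sph_\Lambda=0 \quad \text{and} \quad H_j(G;\Lambda)=0 \qquad (0<j<N-1)
\end{equation}
for every finite product $G$ of symmetric groups.

We first treat a polynomial $\Lambda$-algebra $P$ on generators $x_i$ of even degrees $n_i$. Let $F$ be the free commutative algebra over $C \otimes \Sph_\Lambda$ on one sphere $S^{n_i}$ of weight $n_i$ for each $i$. It has one summand for each monomial $\prod x_i^{r_i}$. This summand lies in weight $n=\sum r_in_i$ and is equal to
\[ W=\Sph_\Lambda \otimes (S^n)_{hG}, \qquad G=\textstyle\prod_i \Sigma_{r_i}. \]
Since the $n_i$ are even, $G$ preserves the orientation of $S^n$. Hence $H_{n+j}(W;\Z) \cong H_j(G;\Lambda)$, and in particular $\pi_nW \cong \Lambda$. By (\ref{gap}) and the Hurewicz theorem, the bottom cell $\Sigma^n\Sph_\Lambda \to W$ has $(n+N-1)$-connective cofibre. Using (\ref{gap}) again, we get $\pi_{n+j}W=0$ for $0<j<N-1$.

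So $\tau_{\leq 0}F=P$, and the cofibre of $F \to P$ is $N$-connective. By Proposition \ref{obstruction} (i), the last term of the cofibre sequence
\[ P \otimes_F L_{F/C} \to L_{P/C} \to L_{P/F} \]
is $N$-connective. The first term is a free $P$-module, hence discrete. Therefore $\ph_j(L_{P/C})=0$ for $0<j<N$. The module $\ph_0(L_{P/C})$ corepresents derivations into discrete modules, so it is naturally isomorphic to the module of K\"ahler differentials $\Omega_P$. We obtain a map $L_{P/C} \to \Omega_P$ with $N$-connective fibre, which is natural for all homomorphisms between such polynomial algebras.

Finally, choose a simplicial resolution $P_\bullet \to A$ by polynomial $\Lambda$-algebras on generators of even degree. Geometric realizations of commutative algebras are computed on underlying objects, so $|P_\bullet| \simeq A$ as commutative $C$-algebras. The required map is
\[ L_{A/C} \simeq |A \otimes_{P_\bullet} L_{P_\bullet/C}| \longrightarrow |A \otimes_{P_\bullet} \Omega_{P_\bullet}| = \LL_{A/\Lambda} \simeq \LL_A. \]
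Its fibre is a colimit of $N$-connective objects and is therefore $N$-connective.
\end{proof}

\subsection{The formality theorem}

We can now prove the main result of this section.

\begin{theo} \label{formal}
Let $R$ and $R'$ be commutative ring spectra whose homotopy rings are identified with the same admissible ring $A$. Let $N \geq 1$, and suppose that every prime $p$ with $2p-2<N$ is invertible in $A$. Then there is an equivalence
\[ T_{N-1}R \simeq T_{N-1}R' \]
of commutative algebras in $\Fil$ which induces the identity of $A$ on $\ph_0$.
\end{theo}

\begin{proof}
If $N$ is odd, then replacing it by $N+1$ does not change the hypothesis and strengthens the conclusion. So we may assume that $N$ is even.

We lift the map $\nu R \to A=T_0R'$ step by step up the Postnikov tower of $\nu R'$. Suppose that we have a lift $\nu R \to T_{j-1}R'$, where $1 \leq j \leq N-1$. By Lemma \ref{nu} (i) and base change, $A \otimes_{\nu R} L_{\nu R/\one} \simeq L_{A/C}$. The $\nu R$-module $\ph_j(\nu R')$ is discrete, and it is the restriction of the $A$-module $A(j)$. By Proposition \ref{obstruction} (ii), the obstruction to a lift to $T_jR'$ therefore lies in
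\[ \Ext^{j+1}_A(L_{A/C},A(j)). \]
We show that this group is zero.

Suppose that $j$ is odd. Since $A$ is even, $\Grmod A$ is the product of the categories of modules concentrated in even degrees and in odd degrees. The module $A(j)$ lies in the second factor. By Proposition \ref{compare} (i), the complex $L_{A/C}$ lies in the derived category of the first. So the group vanishes.

Suppose that $j$ is even. Then $3 \leq j+1 \leq N-1$. The fibre of $L_{A/C} \to \LL_A$ is $N$-connective by Proposition \ref{compare} (ii), so it admits no non-zero map to $\Sigma^{j+1}A(j)$. Hence
\[ \Ext^{j+1}_A(\LL_A,A(j)) \to \Ext^{j+1}_A(L_{A/C},A(j)) \]
is surjective. Its source is zero by Proposition \ref{vanishing}.

We arrive at a map $\nu R \to T_{N-1}R'$, and hence at a map $\varphi \colon T_{N-1}R \to T_{N-1}R'$ which is the identity on $\ph_0$. For $0 \leq j \leq N-1$, the structure map $(T_{N-1}R)_{n+j} \to (T_{N-1}R)_n$ is an isomorphism on $\pi_{n+j}$, and the same holds for $R'$. These isomorphisms commute with $\varphi$ and identify $\ph_j(\varphi)$ with a shift of $\ph_0(\varphi)$. Thus $\varphi$ is an equivalence.
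\end{proof}

\begin{remk} \label{optimal}
The range in Theorem \ref{formal} cannot be improved. Take $R=ku_{(p)}$, $R'=H\pi_*R$ and $N=2p-2$. The spectrum $(T_NR)_0=\tau_{\leq 2p-2}ku_{(p)}$ has a non-trivial $k$-invariant linking $\pi_0$ with $\pi_{2p-2}$, whereas $(T_NR')_0$ is a sum of Eilenberg--Mac Lane spectra.
\end{remk}

\section{Equivalences of module categories}

In this section we recover the homotopy $k$-category of $R$-modules from $T_mR$ and deduce Theorem \ref{theo2}. As explained in the introduction, the strategy is that of \cite{Pst, PP, Bar}.

\subsection{Modules over the truncated Whitehead tower}

Throughout this subsection $R$ is a commutative ring spectrum, $A=\pi_*R$, and $d=\gl A$ is finite. By Lemma \ref{nu} (i), the functor $\nu$ followed by base change is a lax symmetric monoidal functor
\[ T_m \colon \Mod(R) \to \Mod(T_mR). \]
Let $\M_m(R)$ be the full subcategory of those connective $T_mR$-modules $M$ for which $A \otimes_{T_mR} M$ is discrete. For such a module, $A \otimes_{T_mR} M \simeq \ph_0M$. The functor $T_m$ takes values in $\M_m(R)$, again by Lemma \ref{nu} (i), and $\ph_0T_mX=\pi_*X$.

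\begin{lem} \label{maps}
Let $r \geq 0$, and let $X_1,\dots,X_r$ and $Y$ be $R$-modules. The map
\[ \Map_R(X_1 \otimes_R \cdots \otimes_R X_r,Y) \to \Map_{T_mR}(T_mX_1 \otimes_{T_mR} \cdots \otimes_{T_mR} T_mX_r,\,T_mY) \]
induced by $T_m$ is an isomorphism on $\pi_i$ for $0 \leq i \leq m-rd$.
\end{lem}

\begin{proof}
Put $M=\nu X_1 \otimes_{\nu R} \cdots \otimes_{\nu R} \nu X_r$. This module is connective, and its colimit is the tensor product of the $X_i$. By Lemma \ref{nu} (i) and (ii), the map in question is obtained by applying $\Omega^\infty$ to
\[ \map_{\nu R}(M,\nu Y) \to \map_{\nu R}(M,T_mY). \]
It suffices to show that the fibre $\map_{\nu R}(M,\tau_{>m}\nu Y)$ is $(m+1-rd)$-connective.

The $A$-module $A \otimes_{\nu R} M$ is the derived tensor product of the graded modules $\pi_*X_i$. So it is represented by a complex of projective modules in degrees $0,\dots,rd$. Hence for every graded $A$-module $Q$, the spectrum
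\[ \map_{\nu R}(M,\Sigma^jQ) \simeq \map_A(A \otimes_{\nu R} M,\Sigma^jQ) \]
is $(j-rd)$-connective. The Postnikov tower of $\tau_{>m}\nu Y$ exhibits our fibre as the limit of a tower whose layers have this form, with $j=m+1,m+2,\dots$. The homotopy groups of this tower stabilize in each degree, and the claim follows.
\end{proof}

\begin{prop} \label{recover}
If $m \geq d$, then $T_m$ induces an equivalence
\[ h_{m+1-d}\Mod(R) \simeq h_{m+1-d}\M_m(R). \]
\end{prop}

\begin{proof}
The functor is fully faithful by Lemma \ref{maps} with $r=1$. We show that every $M \in \M_m(R)$ lies in the essential image, by induction on the projective dimension of $\ph_0M$.

Call an $R$-module \emph{projective} if it is a retract of a sum of suspensions of $R$. Idempotents split in $\D(R)$, so every projective graded $A$-module is isomorphic to $\pi_*F$ for a projective $R$-module $F$. By Lemma \ref{nu} (iii), for such an $F$ the map
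\[ \ph_0 \colon \pi_0\Map_{T_mR}(T_mF,M) \to \Hom_A(\pi_*F,\ph_0M) \]
is bijective.

If $\ph_0M$ is projective, choose a map $T_mF \to M$ which is an isomorphism on $\ph_0$. Its cofibre is connective and is killed by $A \otimes_{T_mR}-$. This functor preserves the lowest non-zero homotopy object of a connective module, so the cofibre is zero.

Otherwise choose a map $T_mF \to M$ which is surjective on $\ph_0$, and let $M'$ be its fibre. Then $M'$ is connective, and $A \otimes_{T_mR} M'$ is the kernel of $\pi_*F \to \ph_0M$. So $M'$ lies in $\M_m(R)$, and $\ph_0M'$ has smaller projective dimension than $\ph_0M$. By induction, $M' \simeq T_mX'$ for some $R$-module $X'$. By Lemma \ref{maps}, the map $T_mX' \to T_mF$ is induced by a map $f \colon X' \to F$. Since $\pi_*f$ is injective, Lemma \ref{nu} (iii) shows that $T_m$ takes the cofibre of $f$ to $M$.
\end{proof}

\subsection{The general theorem}

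Combining the previous subsection with the formality theorem gives Theorem \ref{theo2}.

\begin{theo} \label{general}
Let $R$ be a commutative ring spectrum such that $A=\pi_*R$ is admissible. Let $d=\gl A$ and $k \geq 1$, and suppose that every prime $p$ with $2p-2<d+k$ is invertible in $A$. Then there is an equivalence
\[ h_k\Mod(R) \simeq h_k\Mod(HA). \]
The induced equivalence $\Psi \colon \D(R) \to \D(A)$ has the following properties.

{\rm (i)} There is a natural isomorphism $H_* \circ \Psi \cong \pi_*$.

{\rm (ii)} If $k \geq 2$, then $\Psi$ is triangulated.

{\rm (iii)} If $k>2d$, then $\Psi$ is symmetric monoidal, and the isomorphism in {\rm (i)} respects products and units.
\end{theo}

\begin{proof}
Put $m=d+k-1$. By Theorem \ref{formal} with $N=d+k$, there is an equivalence of commutative algebras $T_mR \simeq T_mHA$ over $A$. We use it to identify the two symmetric monoidal module categories. This identifies $\M_m(R)$ with $\M_m(HA)$, and we write $\M$ for both. Proposition \ref{recover} gives
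\[ h_k\Mod(R) \simeq h_k\M \simeq h_k\Mod(HA), \]
together with a natural isomorphism $T_m\Psi X \cong T_mX$ in $h_1\M$. Applying $\ph_0$ to this isomorphism proves (i). Part (ii) follows from Proposition \ref{htwo}.

For (iii), note that $m \geq 3d$. We apply Lemma \ref{maps} to $R$ and to $HA$. For $0 \leq r \leq 3$ this gives natural bijections
\[ \Psi_r \colon \Hom_{\D(R)}(X_1 \otimes \cdots \otimes X_r,Y) \cong \Hom_{\D(A)}(\Psi X_1 \otimes \cdots \otimes \Psi X_r,\Psi Y), \]
because both sides are identified with the set of homotopy classes of maps $T_mX_1 \otimes \cdots \otimes T_mX_r \to T_mY$. Both functors $T_m$ are lax symmetric monoidal. Hence the bijections $\Psi_r$ commute with permutations of the variables, and with composition of multilinear maps as long as all arities are at most three. Define
\[ \mu_{X,Y}=\Psi_2(\mathrm{id}_{X \otimes Y}) \colon \Psi X \otimes \Psi Y \to \Psi(X \otimes Y), \qquad \eta=\Psi_0(\mathrm{id}_R) \colon A \to \Psi R. \]
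Then $\Psi_2(f)=\Psi(f) \circ \mu_{X,Y}$ and $\Psi_0(g)=\Psi(g) \circ \eta$. Since $\Psi$ is an equivalence, the Yoneda lemma shows that $\mu$ and $\eta$ are isomorphisms.

It remains to check the axioms of a symmetric monoidal functor. Both composites in the associativity diagram are equal to $\Psi_3$ of the associator $(X \otimes Y) \otimes Z \to X \otimes (Y \otimes Z)$. The symmetry diagram commutes because $\Psi_2$ respects the transposition of the variables. The unit diagrams commute because the bijections respect composition of a bilinear map with a map of arity zero.

Finally, the pairing on homotopy groups induced by a multilinear map is obtained by applying $\ph_0$ to its image under $T_m$. So the isomorphism in (i) respects products and units.
\end{proof}

\begin{coro} \label{realize}
In the situation of Theorem \ref{general}, suppose that $k>2d$. Then there is a functor $B \mapsto R_B$ from graded commutative $A$-algebras to commutative monoids in $\D(R)$, together with a natural isomorphism of $A$-algebras $\pi_*R_B \cong B$.
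\end{coro}

\begin{proof}
The functor $\Grmod A \to \D(A)$ which gives a module the zero differential is lax symmetric monoidal, and its composite with homology is the identity. Compose it with a symmetric monoidal inverse of $\Psi$.
\end{proof}

\subsection{Examples}

Before turning to the spectra of the introduction, we record two other cases of Theorem \ref{general}.

\begin{exmp}
Let $R$ be the function spectrum $KU^{BU(r)_+}$. Its homotopy ring is $\Z[[c_1,\dots,c_r]][u^{\pm 1}]$, with $|c_i|=0$ and $|u|=2$. This ring is admissible, with $I=(c_1,\dots,c_r)$, and it has graded global dimension $r+1$. Inverting primes in $KU$ before forming the function spectrum preserves these properties. So if $\Lambda$ is obtained from $\Z$ by inverting the primes with $2p \leq r+4$, then $\D((KU_\Lambda)^{BU(r)_+})$ is algebraic.
\end{exmp}

\begin{exmp}
The homotopy ring of $\mathit{tmf}[1/6]$ is $\Z[1/6][c_4,c_6]$ \cite{DFHH}. It is $4$-sparse of graded global dimension three, so \cite[Theorem 8.2]{PP} gives an equivalence of homotopy $1$-categories. Theorem \ref{general} gives an equivalence of homotopy $5$-categories.
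\end{exmp}

\section{Elliptic cohomology, connective $K$-theory and Lubin--Tate theory}

In this section we prove Theorem \ref{theo3} and Theorem \ref{theo1}. We refer to \cite{DFHH} for the sheaf $\mathcal O^{\mathrm{top}}$ of commutative ring spectra on the moduli stack of elliptic curves, and to \cite{GH} for the commutative ring structure on Lubin--Tate spectra.

\subsection{Elliptic spectra without flatness}

Consider pairs $(B,\mathcal E)$, where $B$ is a commutative $\Z[1/6]$-algebra and $\mathcal E$ is an elliptic curve over $B$. A morphism $(B,\mathcal E) \to (B',\mathcal E')$ consists of a ring homomorphism $B \to B'$ and an isomorphism of $\mathcal E'$ with the base change of $\mathcal E$. We write $\omega_{\mathcal E}$ for the invertible $B$-module of invariant differentials.

\begin{theo} \label{elliptic}
There is a functor $(B,\mathcal E) \mapsto R_{\mathcal E}$ from such pairs to commutative monoids in $\D(\TMF[1/6])$, together with natural isomorphisms
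\[ \pi_*R_{\mathcal E} \cong \bigoplus_{j \in \Z} \omega_{\mathcal E}^{\otimes j}, \]
where $\omega_{\mathcal E}^{\otimes j}$ lies in degree $2j$. The formal group of $R_{\mathcal E}$ is naturally isomorphic to the formal completion of $\mathcal E$.
\end{theo}

\begin{proof}
The ring $A=\pi_*\TMF[1/6] \cong \Z[1/6][c_4,c_6,\Delta^{-1}]$ is finitely generated and regular of Krull dimension three. It has a unit of non-zero degree, so no homogeneous prime ideal is maximal. Hence $A$ is admissible and $\gl A=2$. The primes with $2p-2<8$ are $2$ and $3$, so Corollary \ref{realize} applies with $k=6$. Evaluation of modular forms makes $\bigoplus_j \omega_{\mathcal E}^{\otimes j}$ into an $A$-algebra, functorially in $(B,\mathcal E)$. Let $R_{\mathcal E}$ be the commutative monoid that the corollary assigns to it.

The spectrum $\TMF[1/6]$ is even, hence complex orientable. Its graded formal group is a formal group over the quotient stack $\operatorname{Spec}(A)/\mathbb G_m$, which is the moduli stack of elliptic curves over $\Z[1/6]$. By the defining property of $\mathcal O^{\mathrm{top}}$, its pullback to each \'etale affine chart is naturally the formal completion of the universal curve. By descent the same holds over the whole stack. The unit $\TMF[1/6] \to R_{\mathcal E}$ is a map of homotopy commutative ring spectra. It therefore identifies the formal group of $R_{\mathcal E}$ with the pullback of this formal group along the map which classifies $\mathcal E$.
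\end{proof}

\subsection{Proof of the main result}

It remains to check the hypotheses of Theorem \ref{general} for the spectra in Theorem \ref{theo1}.

\begin{theo} \label{mainexamples}
{\rm (i)} If $R=ku[1/2]$, or $R=\TMF_1(n)[1/2]$ with $n \geq 4$, then $\D(R)$ and $\D(\pi_*R)$ are triangulated equivalent.

{\rm (ii)} Let $E$ be the Lubin--Tate spectrum of a formal group of height $n<2p-2$ over a perfect field $\kappa$ of characteristic $p$. Then $h_{2p-2-n}\Mod(E) \simeq h_{2p-2-n}\Mod(H\pi_*E)$. The resulting equivalence $\D(E) \sim \D(\pi_*E)$ is triangulated if $n \leq 2p-4$, and it is symmetric monoidal if $3n<2p-2$.
\end{theo}

\begin{proof}
(i) The ring $\pi_*ku[1/2] \cong \Z[1/2][u]$ is admissible of graded global dimension two. For $n \geq 4$ the modular curve $Y_1(n)$ is a smooth affine curve over $\Z[1/2n]$, and $\pi_*\TMF_1(n)[1/2]$ is the coordinate ring of the $\mathbb G_m$-torsor over $Y_1(n)$ associated to $\omega$. This ring is even, finitely generated and regular. Its homogeneous primes correspond to the points of $Y_1(n)$, with the same heights. So it too is admissible of graded global dimension two. The only prime with $2p-2<4$ is $2$, and hence Theorem \ref{general} applies in both cases with $d=k=2$.

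(ii) We have $\pi_*E \cong W(\kappa)[[u_1,\dots,u_{n-1}]][u^{\pm 1}]$, with $|u_i|=0$ and $|u|=2$. This ring is even and regular of graded global dimension $n$. It is complete with respect to $I=(p,u_1,\dots,u_{n-1})$, and the quotient $\kappa[u^{\pm 1}]$ is a graded field. So it is admissible. Every prime smaller than $p$ is invertible in it, and hence Theorem \ref{general} applies with $d=n$ and $k=2p-2-n$. The conditions $k \geq 2$ and $k>2d$ become $n \leq 2p-4$ and $3n<2p-2$.
\end{proof}

\end{document}
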